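\documentclass[conference,a4paper]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\C}{\mathbb C}
\newcommand{\Qi}{\mathbb Q[\mathrm i]}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On Finding Tensor Eigenvectors\\ and Zeros of Positive Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a complex cubical tensor, of any order and any dimension. It has an
eigenvector. How hard is it to find one? We prove that a deterministic Turing
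machine can find a unit vector satisfying the eigenvector equation up
to~$2^{-k}$, in time polynomial in $k$ and in the size of the tensor. The bound
holds for every input and involves no condition number. More generally,
consider a holomorphic section of a Hermitian vector bundle of rank~$r$ on a
compact manifold, and assume that the curvature is positive in $r$ directions,
as happens for Griffiths positive bundles of rank at most the dimension. Then
a point where the section is smaller than~$2^{-k}$ can be found
deterministically, at a cost polynomial in $r$, $k$, and the inverse of a
positivity constant.
\end{abstract}

\section{Introduction}

\noindent
Our subject is the cost of finding one solution of a system of complex
equations, when geometry guarantees that solutions exist. The published
algorithms are mostly of two kinds. Those based on elimination,
such as~\cite{Ren89}, come with worst case bounds. They handle all the
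solutions together, and so they take time exponential in the number of
variables. Those based on homotopy follow a single solution. They are fast on
average, but on a given input their cost is governed by condition numbers,
which can be arbitrarily large.

A good test case is the eigenvector problem for tensors, introduced by
Lim~\cite{Lim05} and Qi~\cite{Qi05}. A tensor of order $d+1$ and side $n+1$
defines a map $f\colon\C^{n+1}\to\C^{n+1}$ whose components are forms of
degree~$d$. An eigenvector is a vector $x\ne0$ such that $f(x)=\lambda x$ for
some~$\lambda$. Every complex tensor has one, and a general tensor has
$1+d+\dots+d^{n}$ of them up to scaling~\cite{CS13}. It is tempting to write
the equations as $f(x)=t^{d-1}x$ and to look for any zero of this homogeneous
system. However, one of its zeros is $x=0$, $t=1$, which tells us nothing. It
is better to regard the eigenvectors as the zeros of a section of a twisted
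tangent bundle of~$\PP^n$, as in~\cite{OO13}. That bundle has positive
curvature, and positive curvature forbids the norm of a section to have a
non-zero minimum. This reasoning belongs to the theory of
Griffiths~\cite{Gri69}; see also~\cite{Som78} for partial positivity. So we
ask: \emph{when curvature forces a zero to exist, does it also lead us to one
quickly?}

Earlier work on questions of this type revolves around the seventeenth
problem of Smale~\cite{Sma98}, which concerns $n$ forms in $n+1$ variables.
Beltr\'an and Pardo~\cite{BP09} gave a randomized algorithm of polynomial
average cost. B\"urgisser and Cucker~\cite{BC11} bounded the expected cost of
such an algorithm on each input, by a quantity quadratic in the condition
number. Lairez~\cite{Lai17} obtained polynomial average cost
deterministically. Breiding~\cite{Bre15} carried the randomized average case
analysis over to eigenpairs of tensors. In the worst case the evidence has
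looked discouraging. Hillar and Lim~\cite{HL13} showed that real versions of
the eigenvalue and eigenvector problems are $\mathsf{NP}$-hard. Aldi,
Gharibian, and Rudolph~\cite{AGR26} proposed the multihomogeneous B\'ezout
theorem as a source of intractable total search problems.

We answer our question affirmatively, with a deterministic algorithm and a
worst case bound. It applies to every bundle whose curvature is positive in as
many directions as its rank. In particular, approximate complex eigenvectors
of tensors can be computed in polynomial time, to exponential accuracy.

Accuracy refers throughout to the residual of the equations. Thus the vector
we compute is an exact eigenvector of a tensor exponentially close to the
given one. For a badly conditioned tensor, we do not claim that it is close to
an exact eigenvector of the input.

The proof rests on an algorithmic form of the maximum principle. A fibre of a
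holomorphic map from a ball of~$\C^m$ to~$\C^{m-1}$ reaches the boundary of
the ball, and it does so at a point where a chosen coordinate is no smaller
than where we started. We find such a point, approximately, by integrating in
complex time a vector field tangent to the fibres. The fibre may have
exponentially many branch points, and we make no attempt to locate them. We
show instead that every step, taken in the right direction, increases a
bounded potential built from the Taylor coefficients of the flow. Three
ingredients are borrowed. The curve that we follow is a complex version of the
one in Smale's global Newton method~\cite{Sma76}. Reading the step size off
the Taylor coefficients is customary in high order
integrators~\cite{JZ05}. Choosing each step among several directions of
complex time is a device used in~\cite{FW11}.

Bundles that are only semipositive remain out of our reach, and with them the
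general problem of~\cite{AGR26}. We return to this in
Section~\ref{sect-addenda}.

\section{Preliminaries \& Notations}

\noindent
We write $|\cdot|$ for the Euclidean norm and for the associated operator norm.
The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in its first
argument. The open ball of radius~$R$ about the origin is~$RB$, in a dimension
given by the context. The notation $\|\cdot\|$ is reserved for the norm in a
Hermitian bundle. Bundles and sections are always holomorphic.

We use two measures of cost. For general holomorphic data, we count arithmetic
operations and comparisons of real numbers, together with queries of the
following kind.

\begin{definition}[jet query]
A jet query to a holomorphic map~$G$ consists of an integer~$K$, in unary, and
a polynomial curve~$q(t)$ with $q(0)$ in the domain of~$G$. The answer is the
Taylor expansion of $G(q(t))$ at~$0$ up to order~$K$.
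\end{definition}

Jet queries also give the expansion of $DG(q(t))$, because
\[
G\bigl(q(t)+t^{K+1}u\bigr)-G\bigl(q(t)\bigr)\equiv t^{K+1}DG\bigl(q(t)\bigr)u
\]
modulo $t^{2K+2}$. For polynomial data, we count the steps of a Turing machine.
Polynomials are then given by \emph{formul\ae}, that is, by expressions built
from variables and constants in~$\Qi$ using $+$, $-$, and~$\times$. The size of
a formula is its length in bits. This covers tensors given by their entries,
and lists of monomials with exponents in unary.

We need three standard facts. The first collects the estimates of Cauchy and
Schwarz, for vector valued maps.

\begin{fact}\label{th-cauchy}
Let $h$ be holomorphic on~$RB$, with $|h|\le H$. Then $|Dh|\le H/(R-R')$
on~$R'B$, for $R'<R$. If $h=\sum c_it^i$ is a function of one variable, then
$|c_i|\le HR^{-i}$. If moreover $c_0=\dots=c_K=0$, then
$|h(t)|\le H(|t|/R)^{K+1}$.
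\end{fact}

\begin{fact}\label{th-ode}
Let $\xi$ be a holomorphic vector field with $|\xi|\le H$ on the ball of
radius~$R$ about~$x$. Then the solution of $q'=\xi(q)$, $q(0)=x$ is holomorphic
on the disc $|t|<R/H$, and it maps this disc into that ball.
\end{fact}

Let $E$ be a Hermitian bundle on a complex manifold~$X$. Its curvature assigns
to each $w\in E_p$ a Hermitian form~$R_w$ on the tangent space at~$p$. The
third fact is all that we will use about it, and it fixes the sign convention.

\begin{fact}[{\cite[Chapter V, 12.10]{Dem}}]\label{th-frame}
Let $u$ be holomorphic coordinates centred at~$p$. There is a holomorphic frame
of~$E$ near~$p$ in which the norm of a constant vector~$w$ at the point~$u$
satisfies
\[
\|w\|_u^2=|w|^2-R_w(u)+O\bigl(|u|^3|w|^2\bigr)
\]
\end{fact}

We say that $E$ is \emph{positive in $r$ directions} if $R_w$ has at least $r$
positive eigenvalues for every non-zero~$w$. Griffiths positivity is the case
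$r=\dim X$.

\section{Statement of the Results}

\noindent
We begin with the form in which a bundle is presented to an algorithm. The
three theorems that follow are proved in Section~\ref{sect-proofs}, and their
hypotheses are examined in Section~\ref{sect-addenda}.

\begin{definition}[chart of strength $c$]\label{def-chart}
Let $E$ have rank~$r$, let $v\in E_p$, and let $0<c\le1/2$. A chart of
strength~$c$ for~$v$ consists of a holomorphic map $\varphi$ from
$3B\subset\C^r$ to~$X$, with $\varphi(0)=p$, and a holomorphic trivialization
of~$\varphi^*E$. Denoting by $\|\cdot\|_z$ the resulting norm on~$\C^r$ at the
point~$z$, we require
\begin{enumerate}
\item $\|w\|_0=|w|$ and $|w|/2\le\|w\|_z\le2|w|$ for all $w$ and $z$
\item $\|v\|_z\le(1-c|z|^2)|v|$ whenever $|z|\le9/8$.
\end{enumerate}
An \emph{oracle of strength~$c$} for a section~$s$ fixes, on receiving a
point~$p$, a chart of strength~$c$ for~$s(p)$. It then answers jet queries to
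the map $\sigma\colon3B\to\C^r$ that represents~$s$ in this chart, and it
returns $\varphi(z)$ when given~$z$.
\end{definition}

\begin{theorem}\label{th-main-a}
Let $s$ be a section of a Hermitian bundle~$E$ of rank~$r$ on~$X$, with
$\|s\|\le1$. Given a point of~$X$, the numbers $c$ and~$k$, and an oracle of
strength~$c$ for~$s$, a deterministic algorithm finds $p\in X$ with
$\|s(p)\|\le2^{-k}$. Its number of operations and oracle calls is polynomial in
$r$, $1/c$, and~$k$.

If $X$ is compact and $E$ is positive in $r$ directions, then there is $c>0$,
depending only on the Hermitian bundle, such that every section has an oracle
of strength~$c$.
\end{theorem}

For the bundles behind the next two statements, $1/c$ is polynomial in the
input size, and the oracle can be implemented in polynomial time.

\begin{theorem}\label{th-main-b}
The following problem can be solved in deterministic polynomial time.\\
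\textbf{Input}: forms $f=(f_0\dotsc f_n)$ of a common degree $d\ge1$ in $n+1$
variables, and $k$ in unary\\
\textbf{Output}: a unit vector $x\in\Qi^{n+1}$ and $\lambda\in\Qi$ such that
\[
|f(x)-\lambda x|\le2^{-k}
\]
\end{theorem}

The output is an exact eigenpair of
$y\mapsto f(y)-\langle y,x\rangle^d(f(x)-\lambda x)$. This corresponds to a
change of Frobenius norm at most $2^{-k}$ in the tensor.

\begin{theorem}\label{th-main-c}
Let $f_1\dotsc f_r$ be multihomogeneous polynomials in groups of variables
$x_g\in\C^{n_g+1}$, and let $d_{ig}$ be the degree of~$f_i$ in~$x_g$. Assume
that
\[
\sum_{g\,:\,d_{ig}>0}n_g\ge r\qquad\text{for every }i
\]
Then unit vectors~$x_g$ with all $|f_i(x)|\le2^{-k}$ can be computed
deterministically, in time polynomial in $k$ and the input size.
\end{theorem}

With one group, Theorem~\ref{th-main-c} concerns the systems of B\'ezout's
theorem. With two groups it covers the equations $\alpha f(x)=\beta g(x)$ on
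$\PP^1\times\PP^n$, which are the eigenvector equations of a pencil of tensors.

\section{Walking Along a Fibre}\label{sect-walk}

\noindent
No bundle appears in this section. We work in~$\C^m$, with $m\ge2$ and
coordinates $x_0\dotsc x_{m-1}$, and we put $o=(\frac12,0\dotsc0)$. Our target
is the following statement.

\begin{proposition}\label{th-walk}
Let $G\colon3B\to\C^{m-1}$ be holomorphic with $|G|\le1$, and let
$0<\delta,\eps\le1/2$. One can compute deterministically $y\in\Qi^m$ such that
\[
1<|y|\le\tfrac98\qquad |y_0|\ge\tfrac{1-\delta}{2}\qquad|G(y)-G(o)|\le\eps
\]
The number of operations and jet queries is polynomial in $m$, $1/\delta$, and
$\log(1/\eps)$. If $G$ is given by formul\ae, the bit cost is polynomial in the
same quantities and the size of the formul\ae.
\end{proposition}

We proceed in four steps. Lemma~\ref{th-field} provides a vector field that is
not too small at~$o$. Lemma~\ref{th-admissible} bounds the potential, and shows
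that it controls the coordinate~$x_0$. Lemma~\ref{th-circle} allows us to search
a circle by inspecting few of its points. Lemma~\ref{th-step}, which is the
heart of the matter, shows that the potential can always be increased. After
shrinking them, we assume that $\delta$ and~$\eps$ are powers of~$2$.

\begin{lemma}\label{th-field}
One can compute a rational $\mu\in[0,\eps/8]$ with the following properties. Let
\[
\tilde G(x)=G(x)+\mu\,(x_1\dotsc x_{m-1})
\]
and let $\xi$ be the vector of the maximal minors of~$D\tilde G$, taken with
alternating signs. Then on~$2B$ we have
\[
|\tilde G|\le2\qquad|D\tilde G|\le2\qquad|\xi|\le2^{m-1}\qquad D\tilde G\,\xi=0
\]
and moreover $|\xi(o)|\ge\ell$, where $\ell=(\eps/16m)^{m-1}$.
\end{lemma}
\begin{proof}
The first two bounds hold for every $\mu\in[0,\eps/8]$, by
Fact~\ref{th-cauchy}. The third follows from the Cauchy--Binet identity
$|\xi|^2=\det(D\tilde G\,D\tilde G^*)$, and $D\tilde G\,\xi=0$ is Laplace's
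expansion.

The minor of $D\tilde G(o)$ that omits the column of~$x_0$ is a monic polynomial
in~$\mu$ of degree $m-1$. Put $\theta=\eps/8m$. The $(m-1)$-th difference of
this polynomial with step~$\theta$ equals $(m-1)!\,\theta^{m-1}$. It is a
combination of the values at $0,\theta\dotsc(m-1)\theta$, with coefficients
whose moduli add up to~$2^{m-1}$. So one of these values has modulus at least
$(\theta/2)^{m-1}=\ell$, and we can try them all.
\end{proof}

Define holomorphic maps $a_j\colon2B\to\C^m$ by
\begin{equation}\label{eq-rec}
a_1=\xi\qquad\qquad(j+1)\,a_{j+1}=Da_j\,\xi
\end{equation}
The integral curve of~$\xi$ through~$x$ has Taylor series
$x+\sum_{j\ge1}a_j(x)t^j$, and $\tilde G$ is constant along it. Put
$\Lambda=2^m$. Fact~\ref{th-ode} with $R=1/2$ and Fact~\ref{th-cauchy} give
\begin{equation}\label{eq-aj}
|a_j|\le\Lambda^j\quad\text{on }\tfrac32B
\end{equation}

Now we fix the parameters. Let $A=\lceil\delta^{-1}\log_2(2\Lambda/\ell)\rceil$,
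so that $2\Lambda/\ell\le e^{\delta A}$. Let $K$ be the least positive integer
such that
\begin{equation}\label{eq-K}
32\cdot10^6A^3K^2(2/3)^K\le\eps
\end{equation}
and let $\eta=1/(100AK)$. The numbers $A$, $K$, and~$1/\eta$ are polynomial in
$m$, $1/\delta$, and $\log(1/\eps)$. Define
\begin{align*}
\nu(x)&=\max_{1\le j\le K}\left(\frac{|a_j(x)|}{j\eta}\right)^{1/j}\\
\omega(x)&=|x_0|^A\sqrt{1+|x|^2}\\
\Phi(x)&=\omega(x)\,\nu(x)
\end{align*}
One may think of $1/\nu(x)$ as the time for which the Taylor polynomial of the
integral curve stays close to~$x$. The function~$\Phi$ is our potential.

\begin{definition}[admissible point]
A point $x$ is admissible if $|x|\le9/8$ and $\Phi(x)\ge\Phi(o)$.
\end{definition}

\begin{lemma}\label{th-admissible}
If $x$ is admissible, then $|x_0|\ge(1-\delta)/2\ge1/4$ and
$\Phi(x)\le e^{2A}\Phi(o)$. If in addition $|x|\le1$, then $\nu(x)\ge\nu_0$,
where $\nu_0=2^{-A-1}\ell$.
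\end{lemma}
\begin{proof}
By~\eqref{eq-aj} we have $\nu(x)\le\Lambda/\eta$, and by Lemma~\ref{th-field}
we have $\nu(o)\ge\ell/\eta$. Therefore
\[
2^{-A}\ell/\eta\le\Phi(o)\le\Phi(x)\le2|x_0|^A\Lambda/\eta
\]
Comparing the two ends, $|2x_0|^A\ge\ell/2\Lambda\ge e^{-\delta A}$, whence
$|2x_0|\ge1-\delta$. The ratio of the two ends is at most
$(9/4)^Ae^{\delta A}\le e^{2A}$. Finally, if $|x|\le1$ then $\omega(x)\le2$, so
$\nu(x)\ge\Phi(o)/2\ge\nu_0$.
\end{proof}

\begin{lemma}\label{th-circle}
Let $u(t)=\sum c_it^i$ be vector valued and holomorphic near the disc
$|t|\le3\rho/4$, with $|u|\le H$ on this disc. Let $M\ge2$ and
$t_l=\frac\rho2e^{2\pi\mathrm il/M}$. Then
\[
\max_{l}|u(t_l)|\ge\sqrt{|c_0|^2+|c_1|^2\rho^2/4}-3H(2/3)^M
\]
\end{lemma}
\begin{proof}
The discrete Fourier coefficients of $l\mapsto u(t_l)$ are the vectors
$\hat u_b=\sum_{i\equiv b\bmod M}c_i(\rho/2)^i$. By Parseval's identity, the mean
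of $|u(t_l)|^2$ is at least $|\hat u_0|^2+|\hat u_1|^2$. By
Fact~\ref{th-cauchy} we have $|c_i|(\rho/2)^i\le H(2/3)^i$. So the pair
$(\hat u_0,\hat u_1)$ differs from $(c_0,c_1\rho/2)$ by at most
$H\sum_{i\ge M}(2/3)^i=3H(2/3)^M$.
\end{proof}

To absorb the errors of discretization, put
\[
H=2^{A+1}\Lambda^{K+2}\qquad\gamma=\eta^4\,4^{-A}\nu_0^{K+2}/200
\]
and fix an integer $M\ge2$ and a power of two~$\beta$ such that
\begin{equation}\label{eq-err}
3H(2/3)^M+4H\beta\le\gamma
\end{equation}
We can take $M$ and $\log(1/\beta)$ polynomial in our parameters. Notice that
$\beta\le\eta$ and $2\beta\le(2/3)^K$.

\begin{lemma}\label{th-step}
Given an admissible $x$ with $|x|\le1$, one can compute an admissible~$y$ such
that
\[
\Phi(y)\ge\Bigl(1+\frac{\eta^2}{100}\Bigr)\Phi(x)\qquad
|\tilde G(y)-\tilde G(x)|\le4(2/3)^K
\]
\end{lemma}
\begin{proof}
Write $\nu=\nu(x)$, and let $j$ be an index that attains the maximum in its
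definition, so that $|a_j(x)|=j\eta\nu^j$. Choose a rational~$\rho$ with
$3/4\le\rho\nu\le1$, and let
\[
q(t)=x+\sum_{i=1}^Ka_i(x)t^i
\]
Since $|a_i(x)|\rho^i\le i\eta$, we have $|q(t)-x|\le2\eta$ for $|t|\le\rho/2$,
and $|q(t)-x|\le12\eta<1/8$ for $|t|\le3\rho/4$. For each of the points~$t_l$ of
Lemma~\ref{th-circle}, compute a point~$y^l$ within distance~$\beta$
of~$q(t_l)$, having dyadic coordinates of $O(\log(m/\beta))$ bits. We call these
points the candidates. Every candidate~$y$ satisfies $|y-x|\le3\eta$, and
hence $|y|\le9/8$.

First we check that every candidate satisfies the bound on~$\tilde G$. The
curve~$q$ agrees with the integral curve up to order~$K$, so the Taylor
coefficients of $\tilde G(q(t))-\tilde G(x)$ vanish up to order~$K$. This
function is bounded by~$4$ for $|t|\le3\rho/4$. By Fact~\ref{th-cauchy}, it is at
most $4(2/3)^{K+1}$ at~$t_l$. Replacing $q(t_l)$ by~$y^l$ adds at most
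$2\beta\le(2/3)^K$, and the bound follows.

To choose among the candidates, define a holomorphic map~$h$ by
\[
h(y)=\begin{cases}
a_{j-1}(y)&\text{if }j\ge2\\
y_0^A\,\langle\xi(y),\xi(x)\rangle\,(1,y)&\text{if }j=1
\end{cases}
\]
where $(1,y)\in\C^{m+1}$. We take for~$y$ a candidate that maximizes~$|h|$. In
both cases $|h|\le H$ on~$\frac32B$, so $h$ is $4H$-Lipschitz on~$\frac54B$.
Write $h(q(t))=c_0+c_1t+\dotsb$. Lemma~\ref{th-circle} and~\eqref{eq-err} give
\begin{equation}
|h(y)|\ge\sqrt{|c_0|^2+|c_1|^2\rho^2/4}-\gamma\tag{$\star$}
\end{equation}

Assume first that $j\ge2$. In this case $\nu$ increases, while $\omega$ hardly
changes. By~\eqref{eq-rec} we have $c_1=ja_j(x)$. Using $j^2\ge4(j-1)$, we get
\[
|c_1|\frac\rho2=\frac{j^2}{2}\,\eta\nu^{j-1}(\rho\nu)
\ge\frac32(j-1)\eta\nu^{j-1}
\]
Since $\nu\ge\nu_0$, we have $\gamma\le\eta\nu^{j-1}/10$. So $(\star)$ yields
$|a_{j-1}(y)|\ge1.4\,(j-1)\eta\nu^{j-1}$, and therefore
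\[
\nu(y)\ge1.4^{1/K}\nu\ge(1+0.33/K)\,\nu
\]
On the other hand, from $|y-x|\le3\eta$ and $|x_0|\ge1/4$ we obtain
\[
\frac{\omega(y)}{\omega(x)}\ge(1-12\eta)^A(1-3\eta)\ge1-15A\eta=1-\frac{0.15}K
\]
The product of the two factors is at least $1+0.13/K$, which exceeds
$1+\eta^2/100$.

Now assume that $j=1$, so that $|\xi(x)|=\eta\nu$. In this case the gain comes
from the factor $\sqrt{1+|x|^2}$. By the Cauchy--Schwarz inequality and the
bound $|\xi(y)|\le\eta\nu(y)$,
\[
|h(y)|\le\eta|\xi(x)|\,\Phi(y)\qquad\quad|c_0|=\eta|\xi(x)|\,\Phi(x)
\]
So it is enough to show that $|h(y)|\ge(1+\eta^2/100)|c_0|$. We have
$h(q(t))=g(t)\,(1,q(t))$ for a scalar function~$g$, and hence
\[
c_0=g(0)(1,x)\qquad c_1=g'(0)(1,x)+g(0)(0,\xi(x))
\]
The distance of $(0,\xi(x))$ from the line spanned by $(1,x)$ is at least
$|\xi(x)|/\sqrt{1+|x|^2}$. Thus, whatever the value of~$g'(0)$,
\[
|c_1|\frac\rho2\ge\frac{|c_0|\,|\xi(x)|}{1+|x|^2}\cdot\frac\rho2
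\ge\frac{3\eta}{16}|c_0|
\]
The square root in~$(\star)$ is then at least $(1+\eta^2/60)|c_0|$. Moreover
$|c_0|\ge4^{-A}\eta^2\nu_0^2$, so $\gamma\le\eta^2|c_0|/200$. Since
$\frac1{60}-\frac1{200}>\frac1{100}$, we are done.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th-walk}]
Start from~$o$, and apply Lemma~\ref{th-step} until we reach a point~$y$ with
$|y|>1$. All the points visited are admissible. By Lemma~\ref{th-admissible} the
potential can grow by a factor of at most~$e^{2A}$ in total, so the number of
steps is at most
\[
400A/\eta^2=4\cdot10^6A^3K^2
\]
By~\eqref{eq-K} it follows that $|\tilde G(y)-\tilde G(o)|\le\eps/2$, and hence
$|G(y)-G(o)|\le\eps/2+\mu|y|\le\eps$. The remaining conditions on~$y$ hold
because $y$ is admissible.

It remains to bound the cost of a step. We need $a_1\dotsc a_K$ at~$x$ and at the
$M$ candidates. If $q_i$ is the Taylor polynomial of order~$i$ of the integral
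curve through one of these points, then $(i+1)a_{i+1}$ is the coefficient
of~$t^i$ in $\xi(q_i(t))$. We obtain it from jet queries and from determinants
of truncated power series, which can be computed without
division~\cite{Ber84}. The index~$j$ is found by comparing powers of the numbers
$|a_i(x)|^2/(i\eta)^2$. The number~$\rho$ is found by bisection, since
$\nu_0\le\nu\le\Lambda/\eta$. Roots of unity are needed only to polynomially many
bits. So a step takes polynomially many operations.

Finally, suppose that $G$ is given by formul\ae\ of size~$L$. Then $G$ has degree
at most~$L$. Its coefficients have a common denominator of $O(L)$ bits, and the
sum of their moduli is~$2^{O(L)}$. By~\eqref{eq-rec}, bounds of the same kind
hold for $a_1\dotsc a_K$, with $L$ replaced by a polynomial in $L$ and our
parameters. We evaluate these maps only at dyadic points, whose length does not
depend on the number of steps already taken. Therefore their values have
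polynomial length, and so do the coefficients of the truncated series
above.
\end{proof}

\section{From Curvature to Descent}\label{sect-descent}

\noindent
Here we connect the walk with the geometry. We follow the curve on which the
section, read in a chart, stays proportional to its initial value.
Proposition~\ref{th-walk} keeps the factor of proportionality from growing
appreciably. At the end of the walk, either this factor has decreased, or we
have travelled far enough for the curvature to shrink the norm.

\begin{lemma}\label{th-charts}
Let $X$ be compact, and let $E$ have rank~$r$ and be positive in $r$ directions.
There is $c>0$ such that every vector of~$E$ has a chart of strength~$c$.
\end{lemma}
\begin{proof}
It suffices to consider unit vectors. Cover $X$ by finitely many compact sets,
each contained in a coordinate patch on which $E$ is trivial. At each point~$p$
of such a set, use the coordinates of the patch, translated to~$p$. The frame of
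Fact~\ref{th-frame} is obtained from the fixed frame of the patch by a matrix
polynomial of degree two, whose coefficients depend continuously on~$p$. So its
domain and its error term can be taken uniform in~$p$. By compactness, there is
also $\theta>0$ such that the $r$-th largest eigenvalue of~$R_v$ is at
least~$\theta$, for all unit vectors~$v$.

Let $J$ map $\C^r$ isometrically onto the span of $r$ leading eigenvectors
of~$R_v$, and define $\varphi$ by $u=\kappa Jz$. For a small $\kappa>0$,
independent of~$v$, the first condition of Definition~\ref{def-chart} holds, and
$\|v\|_z^2\le1-\theta\kappa^2|z|^2/2$ on~$3B$. We can take $c=\theta\kappa^2/4$.
\end{proof}

\begin{proposition}\label{th-descent}
Let $\|s\|\le1$, and let $\sigma$ represent~$s$ in a chart~$\varphi$ of
strength~$c$ for~$s(p)$. Given $0<\eps\le1/2$, one can compute $z\in\Qi^r$ with
$|z|\le9/8$ such that
\[
\|s(\varphi(z))\|\le(1-c/4)\,\|s(p)\|+48\eps
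\]
The cost is polynomial in $r$, $1/c$, and $\log(1/\eps)$. If $\sigma$ is given by
formul\ae, the bit cost is polynomial in these quantities and their size.
\end{proposition}
\begin{proof}
By the first condition of Definition~\ref{def-chart} we have $|\sigma|\le2$. So
we can apply Proposition~\ref{th-walk}, with $m=r+1$ and $\delta=c/4$, to
\[
G(\tau,z)=\tau\,\sigma(z)/6
\]
Let $v=\sigma(0)$. We obtain $(\tau,z)$ such that $|\tau|^2+|z|^2>1$,
$|z|\le9/8$, $|2\tau|\ge1-c/4$, and $|\tau\sigma(z)-v/2|\le6\eps$. Since
$|\tau|\ge1/4$, we can write
\[
\sigma(z)=\frac v{2\tau}+w\qquad\text{with }|w|\le24\eps
\]
The two conditions on the chart now give
\[
\|s(\varphi(z))\|=\|\sigma(z)\|_z\le\frac{1-c|z|^2}{|2\tau|}\,|v|+48\eps
\]
If $|\tau|\ge2/3$, the fraction is at most $3/4\le1-c/4$. Otherwise $|z|^2>1/2$,
and the fraction is at most $(1-c/2)/(1-c/4)\le1-c/4$. Since $|v|=\|s(p)\|$, the
statement follows.
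\end{proof}

\section{Proof of the Main Results}\label{sect-proofs}

\begin{proof}[Proof of Theorem~\ref{th-main-a}]
The second assertion is Lemma~\ref{th-charts}. For the first, put
$\eps=2^{-k}c/400$ and iterate Proposition~\ref{th-descent}, replacing $p$
by~$\varphi(z)$ each time. With a view to the next two proofs, we allow a further
error of~$2\eps$ in each round. The successive norms~$e_i$ of the section then
satisfy $e_0\le1$ and
\[
e_{i+1}\le(1-c/4)\,e_i+50\eps
\]
Hence $e_i\le(1-c/4)^i+200\eps/c$, and this is at most~$2^{-k}$ after
$\lceil4(k+1)/c\rceil$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main-b}]
We may assume $n\ge1$. Divide $f$ by an integer that bounds the sum of the moduli
of its coefficients, and increase $k$ accordingly. Then $|f(y)|\le|y|^d$ for
all~$y$.

Let $E$ be the bundle of rank~$n$ on~$\PP^n$ whose fibre at the line~$\C y$ is
$\operatorname{Hom}\bigl((\C y)^{\otimes d},\C^{n+1}/\C y\bigr)$. To the element
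that sends $y^{\otimes d}$ to the class of~$w$ we give the norm
$\dist(w,\C y)/|y|^d$. The rule $y^{\otimes d}\mapsto f(y)$ defines a section~$s$
with $\|s\|\le1$. At a unit vector~$x$ its norm is
\begin{equation}\label{eq-res}
|f(x)-\lambda x|\qquad\text{where }\lambda=\langle f(x),x\rangle
\end{equation}
So we only have to implement the oracle of Theorem~\ref{th-main-a}.

We represent points of~$\PP^n$ by unit vectors $x\in\Qi^{n+1}$. Let
$b=(1,0\dotsc0)-x$. The matrix $U=I-bb^*/(1-\bar x_0)$ is unitary, because
$|b|^2=2\operatorname{Re}(1-x_0)$. It has entries in~$\Qi$, and its first column
is~$x$. If $b=0$, we take $U=I$. Put $\kappa=1/3d$ and
\[
y(z)=U(1,\kappa z)\qquad\text{for }z\in3B\subset\C^n
\]
Let $\varphi(z)=\C y(z)$, and identify $w\in\C^n$ with the element of~$E$ that
sends $y(z)^{\otimes d}$ to the class of $U(0,w)$. We have
$|y(z)|^2=1+\kappa^2|z|^2\le1+1/d^2$, and the distance of $U(0,w)$ from $\C y(z)$
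lies between $|w|/|y(z)|$ and~$|w|$. Therefore
\[
\frac{|w|}2\le\frac{|w|}{|y(z)|^{d+1}}\le\|w\|_z\le\frac{|w|}{|y(z)|}
\le\Bigl(1-\frac{\kappa^2|z|^2}4\Bigr)|w|
\]
where the last step uses $(1+u)^{-1/2}\le1-u/4$ on~$[0,1]$. Thus we have a chart of
strength $c=1/(36d^2)$, for every vector of the fibre. Write
$U^*f(y(z))=(g_0(z),g(z))$ with $g(z)\in\C^n$. In our chart the section is
\[
\sigma(z)=g(z)-\kappa\,g_0(z)\,z
\]
which has formul\ae\ of size polynomial in the input and the length of~$x$.

Finally, we must keep the length of~$x$ from growing. By Fact~\ref{th-cauchy},
$f$ is $2^d$-Lipschitz on the closed unit ball, so \eqref{eq-res} is a
$(2^d+2)$-Lipschitz function on the unit sphere. After each round, we replace
$y(z)/|y(z)|$ by a unit vector of $\Qi^{n+1}$ at distance at most
$2\eps/(2^d+2)$. Such a vector is obtained by rounding in stereographic
coordinates, and its length is polynomial in $n$, $d$, and $\log(1/\eps)$. The
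error introduced is at most~$2\eps$, as allowed in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main-c}]
Scale the system so that $\sum_i|f_i|^2\le1$ on the product of the unit balls.
It defines a section of a sum of $r$ line bundles on $\prod_g\PP^{n_g}$, the norm
of $w\in\C^r$ at representatives~$y_g$ being given by
\[
\|w\|^2=\sum_i\frac{|w_i|^2}{\prod_g|y_g|^{2d_{ig}}}
\]
Let $\Delta=\max_i\sum_gd_{ig}$ and $\kappa=1/3\Delta$. At a tuple of rational
unit vectors~$x_g$, take matrices~$U_g$ as above, and put
$y_g=U_g(1,\kappa z_g)$.

Let $v=f(x)$, and choose~$i$ with $|v_i|^2\ge|v|^2/r$. By hypothesis, the
groups~$z_g$ with $d_{ig}>0$ contain at least $r$ coordinates. Keep $r$ of them as
the variable~$z$, and set all the other coordinates to zero. For $z\in3B$, every
denominator above lies between $1$ and $(1+1/\Delta^2)^{\Delta}\le2$. This gives
the first condition of Definition~\ref{def-chart}. The $i$-th denominator is at
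least $1+\kappa^2|z|^2$, so
\[
\|v\|_z^2\le\Bigl(1-\frac{\kappa^2|z|^2}{2r}\Bigr)|v|^2
\]
Hence the chart has strength $c=1/(36r\Delta^2)$ for~$v$. The section is
represented by $\sigma(z)=f(y(z))$. The map~$f$ is $2^\Delta$-Lipschitz on the
product of the unit balls, for the norm $\max_g|x_g|$. So we can round each group
after each round, and conclude as for Theorem~\ref{th-main-b}.
\end{proof}

\section{Addenda}\label{sect-addenda}

\noindent
We end with a remark on exact zeros, an example about our hypothesis, and a
question.

A small residual gives proximity to an exact zero when the section is
transverse, and the price is only logarithmic in the quality of the
transversality.

\begin{observation}
In the setting of Theorem~\ref{th-main-a}, let $0<\alpha\le1$. Assume that
$|D\sigma(0)^{-1}|\le1/\alpha$ in the chart at every point~$p$ with
$\|s(p)\|\le\alpha$. Run the algorithm until $\|s(p)\|\le\alpha^2/8$, which has
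cost polynomial in $r$, $1/c$, and $\log(1/\alpha)$. By Fact~\ref{th-cauchy},
$D\sigma$ is $2$-Lipschitz on~$B$. The first Newton step from~$0$ has length at
most~$\alpha/8$, and $2\cdot\alpha^{-1}\cdot\alpha/8<1/2$. By the
Newton--Kantorovich theorem~\cite{Ort68}, Newton's method for~$\sigma$ started
at~$0$ converges quadratically to an exact zero.
\end{observation}

The number of positive directions in Theorem~\ref{th-main-a} cannot be lowered.

\begin{example}
The bundle $\mathcal O(1)^{\oplus r}$ on~$\PP^{r-1}$ has rank~$r$ and is positive
in $r-1$ directions. Its section $(x_0\dotsc x_{r-1})$ has norm~$1$ everywhere.
\end{example}

There are, nevertheless, semipositive bundles outside our hypothesis all of
whose sections vanish somewhere. The class $\mathsf{MHS}$ of~\cite{AGR26} is
built on them. There, each equation involves a bounded number of small groups of
variables, and a zero exists because the equations can be matched with the
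groups. For such systems our walk may spend all its time moving variables that
do not occur in the largest residual, and then the curvature yields nothing.
Theorem~\ref{th-main-c} excludes this by assumption. We have not been able to
remove the assumption, and we do not know whether $\mathsf{MHS}=\mathsf{FP}$.

\end{document}
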